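\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bfF}{\mathbf F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calX}{\mathcal X}
\newcommand{\fraka}{\mathfrak a}
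\newcommand{\rE}{\mathrm E}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dv}{\mathrm{div}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The growth of the canonical height in $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Qbar$ with ample canonical bundle, and let $X_n$ be the cover that trivializes a given $\bZ_p$-local system modulo $p^n$. We determine the leading term of the canonical height of $X_n$, in every dimension and for every local system. It is $\sigma\cdot n\log p$, where $\sigma$ is an explicit volume integral attached to the Higgs bundles given by the $p$-adic Simpson correspondence. The local constant is at most the rank of the Higgs field, with equality exactly when the Higgs field is log canonical. No semi-stable model of $X_n$ is needed.
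\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The self-intersection of the dualizing sheaf of a stable curve is a basic invariant of Arakelov theory. Its analogue for a canonically polarized variety of any dimension, formed with the K\"ahler--Einstein metric, was studied by Odaka \cite{Oda} and Andreasson--Berman \cite{AB}. After division by the volume, we call it the \emph{canonical height}. This height can grow in a finite \'etale cover, because the cover can be wildly ramified along special fibers. The problem is to find the rate of growth in a tower of congruence covers.

This problem has been studied for particular families of curves, usually with the Arakelov metric. Abbes--Ullmo \cite{AU} and Michel--Ullmo \cite{MU} found the asymptotics for the modular curves $X_0(M)$ of square-free level prime to $6$. Mayer \cite{May} and Grados--von Pippich \cite{GvP} treated $X_1(M)$ and $X(M)$ for certain square-free levels. For semi-stable models of $X_0(M)$ at prime power level, see Banerjee--Chaudhuri \cite{BC} and the recent preprint \cite{X0}. These works rest on explicit integral models. For general covers of curves there are upper bounds, due to K\"uhn \cite{Kuh} and Javanpeykar \cite{Jav}. In higher dimension, arithmetic volumes are known for some Shimura varieties of small level, e.g.\ by Bruinier--Howard \cite{BH}, but semi-stable models are not known to exist at deep level. We know of no formula in the literature for a general tower.

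On the local side, Sen \cite{Sen} compared the ramification filtration and the Lie filtration of a $p$-adic Lie extension of a local field. For imperfect residue fields, Hyodo \cite{Hyo} studied the growth of wild ramification, and He \cite{He} related it to Sen operators. The geometric Sen operator of Pan and Rodr\'iguez Camargo \cite{RC} is the Higgs field of the $p$-adic Simpson correspondence of Faltings \cite{Fal}, Abbes--Gros--Tsuji \cite{AGT} and Heuer \cite{Heu}. We show that this Higgs field solves the problem above for every \'etale $p$-adic Lie tower over a smooth canonically polarized projective variety.

\subsection{Main results}
Let $X$ be a smooth projective variety of dimension $d\geq 1$ over $\Qbar$ with $K_X$ ample. We define its canonical height $h(X)$ without choosing a model (Definition \ref{dfn:height}). If $X$ has a semi-stable model $\calX$ over $\calO_K$ whose dualizing sheaf is relatively ample, then
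\begin{equation}\label{equ:semistable height}
h(X)=\frac{\overline\omega_{\calX/\calO_K}^{\,d+1}}{(d+1)\,[K:\bQ]\,(K_X^d)},
\end{equation}
with the K\"ahler--Einstein metric at infinity.

\subsubsection{An asymptotic formula}
We first describe the constant. Suppose for a moment that $X$ is defined over an algebraically closed field of characteristic $0$, and let $\calN\subset\Omega^1_X$ be a coherent subsheaf of rank $r$. Let $\pi:Y\to X$ be a projective birational morphism with $Y$ smooth. For a prime divisor $E\subset Y$, let $A(E)=1+\ord_EK_{Y/X}$ be its log discrepancy. For $j=0,\dots,r$, let $a_E(j)$ be the least order along $E$ of a $j\times j$ minor of $\pi^*\calN\to\Omega^1_Y(\log E)$. Extend $a_E$ to $[0,r]$ by linear interpolation. Put
\begin{equation}\label{equ:sigma}
\begin{split}
D_{Y,t}&=\sum_{E\subset Y}\max\big(0,\,a_E(t)-A(E)\big)\,E,\\
\sigma(\calN)&=\frac1{(K_X^d)}\int_0^r\inf_Y\vol\big(\pi^*K_X-D_{Y,t}\big)\,dt.
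\end{split}
\end{equation}
We call $\calN$ \emph{log canonical} if $a_E(r)\leq A(E)$ for all $E$. We always have $0\leq\sigma(\calN)\leq r$, and $\sigma(\calN)=r$ exactly when $\calN$ is log canonical (Proposition \ref{prop:sigma}).

Now let $\bL$ be a $\bZ_p$-local system on $X/\Qbar$. It need not descend to a number field. Let $X_n\to X$ be the connected Galois cover cut out by $\bL/p^n$. For an embedding $\iota:\Qbar\to\bC_p$, the $p$-adic Simpson correspondence attaches to $\bL$ a Higgs bundle on $X_\iota=X\otimes_\iota\bC_p$. Let $\calN_\iota\subset\Omega^1_{X_\iota}$ be the subsheaf generated by the matrix entries of its Higgs field. Let $d\iota$ be the Galois-invariant probability measure on the set of embeddings.

\begin{thm}[Theorem \ref{thm:global}]\label{thm:intro-main}
As $n\to\infty$, we have
\[h(X_n)=\Big(\int\sigma(\calN_\iota)\,d\iota\Big)\cdot n\log p+o(n).\]
\end{thm}

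The two extreme cases are as follows.

\begin{cor}\label{cor:intro-extreme}
\begin{enumerate}
\item[(1)] The sequence $h(X_n)$ is bounded if $\calN_\iota=0$ for almost every $\iota$. Otherwise it grows linearly in $n$.
\item[(2)] We have $h(X_n)\leq dn\log p+O(1)$. Moreover, $h(X_n)\sim dn\log p$ if and only if $\calN_\iota=\Omega^1_{X_\iota}$ for almost every $\iota$. If this holds and $\bL$ descends to a number field, then $h(X_n)=dn\log p+O(1)$.
\end{enumerate}
\end{cor}

For local systems that come from a family, the constant can be computed over $\bC$.

\begin{cor}\label{cor:intro-geometric}
Let $f:Z\to X$ be smooth and projective, and let $\bL$ be $\mathrm R^if_*\bZ_p$ modulo torsion. Let $\calN\subset\Omega^1_{X_\bC}$ be the image of the codifferential of the period map of $\mathrm R^if_*\bZ$. Then
\[h(X_n)=\sigma(\calN)\cdot\log p^n+o(n).\]
The constant $\sigma(\calN)$ is independent of $p$. It is positive if and only if the period map is non-constant, and it equals $d$ if and only if the period map is an immersion.
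\end{cor}

\begin{rmk}
The condition $\calN_\iota=\Omega^1$ is the surjectivity of the geometric Sen morphism. By \cite{RC-Shimura}, it holds for the adjoint local system on a connected compact Shimura variety of neat level and of any type. Intermediate values of $\sigma$ are computed in Example \ref{exam:abelian}. Outside the cases of Corollary \ref{cor:intro-extreme}, we obtain no explicit error term. We do not treat covers that ramify along a boundary divisor.
\end{rmk}

\subsubsection{A ramification theorem}
Now let $X$ be smooth and projective over $\bC_p$. At a divisorial point $x$ of its Berkovich space, the logarithmic differentials span a lattice $\Lambda_x$ in the cotangent space. The same construction at a point of $X_n$ above $x$ gives a larger lattice $\Lambda_{x,n}$. Let $\Theta_x$ be the module spanned by the entries of the Higgs field at $x$ in a $\bZ_p$-basis of $\bL$.

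\begin{thm}[Theorem \ref{thm:ramification}]\label{thm:intro-ramification}
There is a constant $c$, depending only on $p$ and the rank of $\bL$, such that for all $x$ and all $n\geq4$,
\[\Lambda_x+p^{-n}\Theta_x\ \subset\ \Lambda_{x,n}\ \subset\ p^{-c}\big(\Lambda_x+p^{-n}\Theta_x\big).\]
\end{thm}

To prove this, we use the integral Simpson correspondence on a smooth chart at each level of the tower. It identifies the Higgs field, up to a small error, with the logarithmic derivatives of the Kummer generators of the next level. We then follow the radius of convergence of divided power Taylor series up the tower.

The uniformity in $x$ is essential for Theorem \ref{thm:intro-main}, because the points that govern the height of $X_n$ approach the degeneracy locus of the Higgs field as $n$ grows. After rescaling by $n$, they converge to valuations that are trivial on $\bC_p$. This is why the answer involves only birational geometry in characteristic $0$.

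\subsection{Organization}
In \S\ref{sec:set-up}, we define the canonical height, split its growth into local terms, and study the invariant $\sigma$. In \S\ref{sec:ramification}, we prove Theorem \ref{thm:intro-ramification}. In \S\ref{sec:local}, we find the asymptotics of one local term. In \S\ref{sec:global}, we deduce the global results and give examples.

\subsection{Notations}
Varieties are connected. For a prime $\ell$, the valuation $v$ of $\bC_\ell$ is normalized by $v(\ell)=1$. We put $C=\bC_p$ and fix a compatible system $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ of roots of unity, which we use to drop Tate twists. We write $R_m=R_m(X)=\mathrm H^0(X,mK_X)$. A \emph{modification} of $X$ is a projective birational morphism $\pi:Y\to X$ with $Y$ smooth. The modifications form a directed set. The rank of $\bL$ is denoted by $N$.

\section{Basic set-up}\label{sec:set-up}

In \S\ref{ssec:lattices} and \S\ref{ssec:norms} we work over $C$. These two subsections apply equally with any other prime in place of $p$.

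\subsection{K\"ahler lattices}\label{ssec:lattices}
Let $X$ be a smooth projective variety of dimension $d$ over $C$. A point $x\in X^\an$ is \emph{divisorial} if it is a valuation $v_x$ of $C(X)$ whose residue field has transcendence degree $d$ over that of $C$. Let $X^\dv$ be the set of such points. For $x\in X^\dv$, let $F$ be the completion of $C(X)$ at $x$. Its value group is $\bQ$. Let $\bfF$ be a completed algebraic closure of $F$, and let $G_F$ be the absolute Galois group.

By the reduced fiber theorem \cite{BLR}, $x$ has a \emph{chart}. This is an affinoid domain with Shilov boundary $\{x\}$ whose ring $S$ of power-bounded functions is $p$-completely \'etale over $\calO_C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. The ring $\calO_F$ is the $p$-adic completion of a localization of $S$. So the derivations $\partial_i=T_i\,\partial/\partial T_i$ act on $F$ and preserve $\calO_F$. Put
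\[\Omega_F=\Omega^1_{C(X)/C}\otimes_{C(X)}F,\qquad \Lambda_x=\Lambda_F=\bigoplus_{i=1}^d\calO_F\cdot\dlog T_i .\]
As $F^\times=C^\times\calO_F^\times$, the lattice $\Lambda_F$ is the $\calO_F$-span of $\dlog F^\times$. Hence it does not depend on the chart. It is the unit ball of Temkin's K\"ahler seminorm \cite{Tem}. We view elements of $\Omega_F^\vee$ as derivations of $F$ and of its finite extensions.

By Krasner's lemma, a finite extension $F'$ of $F$ is a field of the same kind. We have $\Omega_{F'}=\Omega_F\otimes_FF'$, and we compare lattices after extending scalars to $\calO_\bfF$. Then $\Lambda_F\subset\Lambda_{F'}$, with equality if $F'/F$ is unramified. Since the value group is divisible, the inertia group of a finite Galois extension of $F$ is a $p$-group.

For a lattice $\Lambda\subset\Omega_F\otimes\bfF$ and an $m$-canonical form $s$, let $v_\Lambda(s)$ be the valuation of the ratio of $s$ to a generator of $(\det\Lambda)^{\otimes m}$. It increases with $\Lambda$.

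\subsection{Norms on the canonical ring}\label{ssec:norms}
We write norms additively. Thus a \emph{norm} on a finite-dimensional $C$-vector space $V$ is a function $w$ such that $p^{-w}$ is an ultrametric norm. For $0\neq\mathbf s\in\det V$, let $w^{\det}(\mathbf s)$ be the supremum of $\sum w(s_i)$ over all bases with $\bigwedge s_i=\mathbf s$. For two norms, put $\delta(V;w,w')=w^{\det}(\mathbf s)-w'^{\det}(\mathbf s)$.

Determinant norms are multiplicative in short exact sequences \cite[\S2]{BE}. So if $b_1\leq w-w'\leq b_2$ on $V$ and $V'\subset V$ has codimension $e$, then
\begin{equation}\label{equ:codim}
b_1e\leq\delta(V;w,w')-\delta(V';w,w')\leq b_2e .
\end{equation}
Suppose that $(s_i)$ is a basis, and that linear forms $l_i$ satisfy $\det(l_i(s_j))=1$ and $v(l_i(s))\geq w(s)-b_i$ for all $s$. Expanding the determinant gives
\begin{equation}\label{equ:Hadamard}
\sum w(s_i)\leq w^{\det}\Big(\bigwedge s_i\Big)\leq\sum b_i .
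\end{equation}

Assume that $K_X$ is ample. A \emph{graded norm} is a family of norms $w$ on the $R_m$ with $w(ss')\geq w(s)+w(s')$. Let $\calL$ be a $\bQ$-line bundle extending $K_X$ on a projective $\calO_C$-model of $X$. Its supremum norm $w_\calL$ is a graded norm, and it is computed on a fixed finite set of divisorial points, the Shilov points \cite[\S6]{BE}. A graded norm is \emph{bounded} if it differs from $w_\calL$ by $O(m)$ on $R_m$. For two bounded graded norms, the limit
\[\rE(w,w')=\lim_{m\to\infty}\frac{\delta(R_m;w,w')}{m\dim R_m}\]
exists by a theorem of Chen--Maclean (\cite{CM}, \cite[\S9]{BE}). Clearly $\rE(w,w'')=\rE(w,w')+\rE(w',w'')$.

\begin{dfn}
The \emph{K\"ahler norm} of $X$ is $w_X(s)=\inf_{x\in X^\dv}v_{\Lambda_x}(s)$.
\end{dfn}

\begin{lem}\label{lem:Kahler norm}
The K\"ahler norm is a bounded graded norm. It equals $w_\calL$ if the model is smooth or semi-stable and $\calL$ is its dualizing sheaf.
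\end{lem}
\begin{proof}
Cover $X^\an$ by finitely many compact sets, each lying over an affine open with \'etale coordinates $z_1,\dots,z_d$. After scaling, the $z_i$ are bounded by $1$ on the compact set. Then $dz_1\wedge\dots\wedge dz_d\in\det\Lambda_x$ there, so $w_X\geq w_\calL-O(m)$. Evaluation at the Shilov points gives $w_X\leq w_\calL+O(m)$.

In the semi-stable case, $\calL$ is \'etale locally generated by a wedge product of logarithmic differentials. This generator lies in $\det\Lambda_x$ for every $x$, and it generates $\det\Lambda_x$ at the Shilov points.
\end{proof}

\begin{lem}\label{lem:cover}
Let $f:X'\to X$ be a finite \'etale Galois cover, and let $w'$ be the restriction of $w_{X'}$ to $\bigoplus R_m(X)$. Then $\rE(w_{X'},w_{f^*\calL})=\rE(w',w_\calL)$.
\end{lem}
\begin{proof}
Put $e=\deg f$. Choose $b$ and sections $t_1,\dots,t_e\in R_b(X')$ that are linearly independent over $C(X)$. Consider
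\[R_{m-b}(X)^e\xrightarrow{\ \alpha\ }R_m(X')\xrightarrow{\ \beta\ }R_{m+b}(X)^e,\qquad \alpha((s_i)_i)=\sum s_it_i,\quad\beta(s)=(\Tr(st_i))_i .\]
Both maps are injective, with cokernels of dimension $O(m^{d-1})$. The two norms on $X'$ are graded and Galois-invariant, so each map lowers each norm by at most $O(1)$.

The matrix of $\beta\alpha$ has a non-zero determinant $\Delta$, independent of $m$. As there are finitely many Shilov points, $w_\calL(\Delta s)\leq w_\calL(s)+O(1)$. By Cramer's rule, $\beta\alpha$ raises the model norm by at most $O(1)$. Hence $\alpha$, and $\beta$ on the image of $\alpha$, preserve the model norms up to $O(1)$. Write $\delta(-)$ for $\delta(-;w_{X'},w_{f^*\calL})$. Using \eqref{equ:codim}, we get
\[e\,\delta(R_{m-b}(X))-O(m^d)\leq\delta(R_m(X'))\leq e\,\delta(R_{m+b}(X))+O(m^d).\]
Divide by $m\dim R_m(X')$ and let $m\to\infty$.
\end{proof}

\subsection{The canonical height}
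Let $X$ be smooth and projective over $\Qbar$ with $K_X$ ample, and descend it to a number field $K$. At each complex embedding, give $K_X$ the metric induced by the K\"ahler--Einstein metric with $\mathrm{Ric}(\omega)=-\omega$, and give $R_m$ the $L^2$-norm. For a non-zero $K$-rational element $\mathbf s\in\det R_m$, put
\[\widehat{\deg}\,R_m=\frac1{[K:\bQ]}\Big(\sum_\ell\log\ell\sum_{\iota:K\to\bC_\ell}w_{X_\iota}^{\det}(\mathbf s)-\sum_{\iota:K\to\bC}\log\|\mathbf s\|_\iota\Big).\]
The sum is finite by Lemma \ref{lem:Kahler norm}, and it depends on neither $K$ nor $\mathbf s$.

\begin{dfn}\label{dfn:height}
The \emph{canonical height} of $X$ is $h(X)=\lim\widehat{\deg}\,R_m/(m\dim R_m)$, where $m\to\infty$ through sufficiently divisible integers.
\end{dfn}

To see that the limit exists, choose a projective model over $\calO_K$ with a relatively ample $\bQ$-line bundle $\calL$ extending $K_X$. Over almost all primes, the model is smooth and $\calL$ is its canonical bundle. The arithmetic Hilbert--Samuel formula \cite[Th. 1.4]{Zha} computes the analogous limit for the model norms. This gives
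\begin{equation}\label{equ:height via model}
h(X)=\frac{\overline\calL^{\,d+1}}{(d+1)[K:\bQ](K_X^d)}+\sum_\ell\log\ell\int_{\iota:\Qbar\to\bC_\ell}\rE(w_{X_\iota},w_{\calL_\iota})\,d\iota .
\end{equation}
Together with Lemma \ref{lem:Kahler norm}, it also proves \eqref{equ:semistable height}.

\begin{prop}\label{prop:local terms}
Let $f:X'\to X$ be a finite \'etale Galois cover over $\Qbar$, and let $w'_\iota$ be the restriction of $w_{X'_\iota}$ to $\bigoplus R_m(X_\iota)$. Then
\[h(X')-h(X)=\sum_\ell\log\ell\int_{\iota:\Qbar\to\bC_\ell}\rE(w'_\iota,w_{X_\iota})\,d\iota .\]
The integrands are locally constant, and they vanish for almost all $\ell$.
\end{prop}
\begin{proof}
Enlarge $K$ so that the cover is defined over it. Apply \eqref{equ:height via model} to $X$, and to $X'$ with the bundle $f^*\calL$ on the normalization of the model in $X'$. The K\"ahler--Einstein metric of $X'$ is pulled back from $X$, so the first terms agree by the projection formula. Now use Lemma \ref{lem:cover}.
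\end{proof}

\subsection{The invariant $\sigma$}\label{ssec:sigma}
Let $X$ be smooth and projective over an algebraically closed field of characteristic $0$, with $K_X$ ample. Let $\calN\subset\Omega^1_X$ have rank $r$. For a prime divisor $E$ on a modification $Y$, let $\Omega_E$ be the stalk of $\Omega^1_Y(\log E)$ at the generic point of $E$. It contains $\dlog f$ for every non-zero rational function $f$, and it contains the stalk of $\pi^*\Omega^1_X$ with colength $A(E)$. By the theory of elementary divisors, $a_E$ is convex and non-decreasing, with integral slopes and $a_E(0)=0$.

Let $\varpi$ be a uniformizer at $E$. If $M\subset\Omega_E$ has colength $e$, then
\begin{equation}\label{equ:colength}
\varpi^e\wedge^j\Omega_E\subset\wedge^jM\quad\text{for all }j.
\end{equation}
Let $\fraka_j$ be the ideal of $j\times j$ minors of $\calN\subset\Omega^1_X$. Taking $M=\pi^*\Omega^1_X$, we get
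\begin{equation}\label{equ:minors}
a_E(j)\leq\ord_E\fraka_j+A(E),\quad\text{with equality if }j=r=d.
\end{equation}
In particular, the sum defining $D_{Y,t}$ is finite. Define graded linear series by
\[V^t_{Y,m}=\{s\in R_m\mid \ord_E(s)\geq m(a_E(t)-A(E))\text{ for all }E\subset Y\},\qquad V^t_m=\bigcap_YV^t_{Y,m}.\]
Then $V^t_Y$ is the complete linear series of $\pi^*K_X-D_{Y,t}$, and it decreases with $Y$ and with $t$. So the integrand
\[\Phi(t)=\inf_Y\vol(\pi^*K_X-D_{Y,t})\]
of \eqref{equ:sigma} is non-increasing.

\begin{prop}\label{prop:sigma}
\begin{enumerate}
\item[(1)] If $r>0$, then $0<\sigma(\calN)\leq r$.
\item[(2)] We have $\sigma(\calN)=r$ if and only if $\calN$ is log canonical.
\item[(3)] We have $\sigma(\calN)=d$ if and only if $\calN=\Omega^1_X$.
\item[(4)] Let $D$ be a simple normal crossings divisor on a modification $Y$, containing the exceptional locus. Suppose that for each $j\leq r$, the $j\times j$ minors of $\pi^*\calN\to\Omega^1_Y(\log D)$ generate the ideal of a divisor supported on $D$. Then the infimum in \eqref{equ:sigma} is attained at $Y$.
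\end{enumerate}
\end{prop}
\begin{proof}
For Item (1): The ideal $\fraka_1$ has positive log canonical threshold. By \eqref{equ:minors}, $a_E(1)/A(E)$ is bounded independently of $E$. So $D_{Y,t}=0$ for all $Y$ when $t$ is small. The upper bound is clear.

For Item (2): If $\calN$ is log canonical, all $D_{Y,t}$ vanish. Otherwise, there are $E$ and $b>0$ with $D_{Y,t}\geq bE$ for all $t$ near $r$. Take a flag starting with $E$. Since $K_X$ is ample, the Okounkov body of $\pi^*K_X$ meets the hyperplane $\alpha_1=0$. The values of sections of $\pi^*K_X-bE$ lie in the part $\alpha_1\geq b$ of this convex body. So $\vol(\pi^*K_X-bE)<(K_X^d)$ by \cite{LM}.

For Item (3): This follows from Item (2) and the equality in \eqref{equ:minors}.

For Item (4): Let $E$ be a prime divisor on a modification dominating $Y$, and let $e$ be the colength of $\Omega^1_Y(\log D)$ in $\Omega_E$. Write $D=\sum D_i$. Then $A(E)=\sum A(D_i)\ord_ED_i+e$, while \eqref{equ:colength} gives $a_E(t)\leq\sum a_{D_i}(t)\ord_ED_i+e$. Thus $a_E(t)-A(E)\leq\ord_ED_{Y,t}$, and $V^t_Y=V^t$.
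\end{proof}

We do not know whether a modification as in Item (4) always exists. The next lemma replaces it. It uses the approximation by multiplier ideals that goes back to Demailly--Ein--Lazarsfeld \cite{DEL}.

\begin{lem}\label{lem:finite}
For $0<t'<t\leq r$, there is a modification $Y$ with $V^t_{Y,m}\subset V^{t'}_m$ for all $m\geq1$.
\end{lem}
\begin{proof}
We may assume that no $V^t_Y$ vanishes in all positive degrees. Choose an integer $q$ with $qt/(q+1)\geq t'$. Let $\calJ_Y\subset\calO_X$ be the asymptotic multiplier ideal of $V^t_Y$ with coefficient $q$. We use three standard facts \cite[Ch. 9 and 11]{Laz}.
\begin{enumerate}
\item[(i)] For $H$ very ample, $\calJ_Y\otimes\calO_X((q+1)K_X+(d+1)H)$ is globally generated.
\item[(ii)] For $E\subset Y$, we have $\ord_E\calJ_Y\geq q(a_E(t)-A(E))-A(E)$.
\item[(iii)] By subadditivity, the base ideal of $V^t_{Y,qm}$ is contained in $\calJ_Y^m$.
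\end{enumerate}
The ideals $\calJ_Y$ decrease with $Y$. By (i), they are determined by subspaces of one finite-dimensional space. So there is a $Y$ with $\calJ_{Y'}=\calJ_Y$ for every $Y'$ dominating $Y$. For this $Y$, the inequality (ii) holds for every divisor $E$ over $X$. If $s\in V^t_{Y,m}$, then (iii) applied to $s^q$ gives
\[(q+1)\ord_E(s)\geq q\ord_E(s)\geq m\big(qa_E(t)-(q+1)A(E)\big).\]
By convexity, $\frac q{q+1}a_E(t)\geq a_E(t')$. So $s\in V^{t'}_m$.
\end{proof}

\section{Higgs fields and ramification}\label{sec:ramification}

In this section, $X$ is smooth and projective over $C$, and $\bL$ is a $\bZ_p$-local system of rank $N$ on $X$.

\subsection{The Higgs field}\label{ssec:Higgs}
By \cite[Th. 1.0.3]{RC}, the pro-\'etale vector bundle $\bL\otimes\widehat\calO_X$ carries a canonical Higgs field $\theta$ with values in $\Omega^1_X$. It is functorial and compatible with pull-back. On a chart $S$, it is computed as follows, up to a sign convention that does not matter here. Let $S_\infty$ be the completed extension obtained by adjoining all $p$-power roots of the $T_i$, and let $\Gamma=\bZ_p^d$ be its Galois group. Suppose that the sections over $S_\infty[1/p]$ have a basis on which $\gamma=(\gamma_i)\in\Gamma$ acts by $\exp(\sum\gamma_i\vartheta_i)$ with $\vartheta_i\in\Mat_N(S)$. Then the matrix of $\theta$ in this basis is $\sum\vartheta_i\dlog T_i$.

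A Higgs bundle $(\calH,\vartheta)$ on $X$ is \emph{associated} to $\bL$ if $(\calH\otimes\widehat\calO_X,\vartheta)$ is pro-\'etale locally isomorphic to $(\bL\otimes\widehat\calO_X,\theta)$. We use two known results.
\begin{itemize}
\item An associated Higgs bundle exists. Indeed, the $p$-adic Simpson correspondence \cite[Th. 5.1]{Heu} obtains a Higgs bundle by twisting $\bL\otimes\widehat\calO_X$ by an invertible module over the spectral algebra of $\theta$. It is algebraic by GAGA.
\item Suppose that $\bL$ is $\mathrm R^if_*\bZ_p$ modulo torsion, for a smooth projective $f$ defined over a finite extension of $\bQ_p$. Then the graded Gauss--Manin bundle, with its Kodaira--Spencer field, is associated to $\bL$ (\cite[Th. 8.8]{Sch}, \cite[Th. 2.1]{LZ}, \cite[\S3]{RC}).
\end{itemize}
Fix any associated Higgs bundle, and let $\calN\subset\Omega^1_X$ be generated by the matrix entries of $\vartheta$.

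For $x\in X^\dv$, a basis of the stalk of $\bL$ gives a representation $\rho:G_F\to\GL_N(\bZ_p)$ and a matrix $(\theta_{ab})$ with entries in $\Omega_F\otimes\bfF$. Let $\Theta_x$ be the $\calO_\bfF$-span of these entries. It does not change when $X$ is replaced by a finite \'etale cover. Let $F_n$ be the splitting field of $\rho$ modulo $p^n$. It is the completed function field of $X_n$ at a point above $x$. Put $\Lambda_{x,n}=\Lambda_{F_n}$.

\begin{lem}\label{lem:comparison}
Let $U\subset X$ be an affine open, let $\eta_1,\dots,\eta_q$ generate $\calN$ on $U$, and let $Q\subset U^\an$ be compact. There is a constant $b$ such that $p^b\Theta_x\subset\sum\calO_\bfF\,\eta_i\subset p^{-b}\Theta_x$ for all $x\in Q\cap X^\dv$.
\end{lem}
\begin{proof}
The set $Q$ lies in an affinoid of $U^\an$. Cover it by finitely many affinoid perfectoid objects of the pro-\'etale site, on which $\bL$ and $\calH$ are trivial and the two Higgs bundles are isomorphic. On each of them, the $\theta_{ab}$ and the $\eta_i$ are linear combinations of each other. The finitely many coefficients are bounded functions.
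\end{proof}

\subsection{The Higgs field and Kummer classes}
Fix $x\in X^\dv$ and a chart $S$. Let $\overline S$ be the completed integral closure of $S$ in the universal pro-finite-\'etale cover of $S[1/p]$. Let $\Pi$ be its Galois group, and put $H=\ker(\Pi\to\Gamma)$. We use the following standard facts, for all $s\geq1$ (\cite{Fal}, \cite[\S\S4--5]{Sch}).
\begin{enumerate}
\item[(a)] By almost purity, $\overline S^H=S_\infty$, and $p$ kills both $\mathrm H^1(H,\overline S/p^s)$ and the cokernel of $S_\infty/p^s\to(\overline S/p^s)^H$.
\item[(b)] We have $S_\infty=S\oplus P$, where $P$ is the completed sum of the $S\cdot T^\alpha$ over the non-zero $\alpha\in(\bZ[1/p]\cap[0,1))^d$. The group $\mathrm H^1(\Gamma,P/p^s)$ is killed by $p$.
\end{enumerate}
The same statements hold for $(\calO_F,\calO_\bfF,G_F)$ in place of $(S,\overline S,\Pi)$.

For $u\in F^\times$, let $\kappa_u:G_F\to\bZ_p$ be its Kummer character. The surjection $G_F\to\Gamma$ has coordinates $\gamma_i=\kappa_{T_i}$. The next lemma is the usual cocycle computation on the torsor of liftings, cf.\ \cite{AGT} and \cite[\S3.1]{SW}.

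\begin{lem}\label{lem:dlog}
For $u\in\calO_F^\times$, the cocycle $(\zeta_p-1)\big(\kappa_u-\sum_i\gamma_i\,\partial_iu/u\big)$ is the coboundary of an element of $\calO_\bfF$.
\end{lem}
\begin{proof}
Put $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$. By \'etaleness, $\calO_F$ has a unique $p$-complete flat lifting $\widetilde\calO_F$ over $(\mathrm W(\calO_C^\flat)/\xi^2)\langle T^{\pm1}\rangle$. Likewise, the inclusion $\calO_F\subset\calO_\bfF$ has a unique lifting $\psi:\widetilde\calO_F\to\mathrm W(\calO_\bfF^\flat)/\xi^2$ with $\psi(T_i)=[T_i^\flat]$. For $g\in G_F$, the difference $g\psi-\psi$ is the derivation $([\epsilon]-1)\sum\gamma_i(g)\partial_i$. On the other hand, $g[u^\flat]=\big(1+([\epsilon]-1)\kappa_u(g)\big)[u^\flat]$.

Lift $u$ to $\widetilde u$, and write $[u^\flat]/\psi(\widetilde u)=1+\xi b$ with $b\in\calO_\bfF$. As $[\epsilon]-1=\xi\cdot(\zeta_p-1)$ modulo $\xi^2$, the cocycle in the statement is $g\mapsto(g-1)b$.
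\end{proof}

\begin{prop}\label{prop:Kummer}
Suppose that $\bL/p^k$ is constant on $X$, where $k\geq4$.
\begin{enumerate}
\item[(1)] The module $\Theta_x$ is generated by finitely many elements of $\Omega_F$.
\item[(2)] There are units $u_{ab}\in\calO_F^\times$ whose $p$-th roots generate $F_{k+1}$ over $F$, such that
\[\theta_{ab}\equiv p^k\dlog u_{ab}\pmod{p^{2k-4}\Lambda_F}.\]
In particular, $\Theta_x\subset p^k\Lambda_F$.
\end{enumerate}
\end{prop}
\begin{proof}
We first carry out Faltings' descent of small representations, keeping track of the congruences. View $\rho$ as a cocycle $\Pi\to1+p^k\Mat_N(\overline S)$. To \emph{modify} a cocycle $M$ by a matrix $b$ means to replace it by $g\mapsto(1+b)^{-1}M_g\,g(1+b)$.

\textbf{Step 1:} Suppose that $M|_H\equiv1$ modulo $p^s$, with $s\geq k$. Then $M|_H-1$ is an additive cocycle modulo $p^{2s}$. By (a), there is $b\in p^{s-1}\Mat_N(\overline S)$ with $M_g-1\equiv(1-g)b$ modulo $p^{2s-1}$ for $g\in H$. After modifying by $b$, we have $M|_H\equiv1$ modulo $p^{2s-2}$. In the limit we get a cocycle that is trivial on $H$. It comes from a cocycle $M:\Gamma\to1+p^{k-1}\Mat_N(S_\infty)$.

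\textbf{Step 2:} Write $M=M'+M''$ according to $S_\infty=S\oplus P$. Suppose that $M''\equiv0$ modulo $p^s$, with $s\geq k-1$. The $P$-component of the cocycle relation shows that $M''$ is an additive cocycle modulo $p^{s+k-1}$. By (b), there is $b\in p^{s-1}\Mat_N(P)$ with $M''_\gamma\equiv(1-\gamma)b$ modulo $p^{s+k-2}$. The modified cocycle is congruent to $M'$ modulo $p^{s+k-3}$. Since $k\geq4$, this process converges.

We obtain $B\in1+p^{k-2}\Mat_N(\overline S)$ and commuting matrices $\vartheta_i\in p^{k-1}\Mat_N(S)$ such that
\begin{equation}\label{equ:descent}
\rho(g)\,g(B)=B\exp\Big(\sum\gamma_i(g)\vartheta_i\Big).
\end{equation}
Hence $(\theta_{ab})=B\big(\sum\vartheta_i\dlog T_i\big)B^{-1}$. This proves Item (1). It also shows that $(\theta_{ab})\equiv\sum\vartheta_i\dlog T_i$ modulo $p^{2k-3}\Lambda_F$.

\textbf{Step 3:} Restrict to $G_F$. The entries of $p^{-k}(\rho-1)$ are homomorphisms modulo $p^k$. By Kummer theory, they are the reductions of characters $\kappa_{u_{ab}}$, and we may take the $u_{ab}$ to be units. Their $p$-th roots generate $F_{k+1}$. By \eqref{equ:descent},
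\[\rho(g)-1\equiv\sum\gamma_i(g)\vartheta_i+(1-g)B\pmod{p^{2k-3}}.\]
So, by Lemma \ref{lem:dlog}, the homomorphism
\[\chi=\sum_i\gamma_i\cdot\big(\vartheta_{i,ab}-p^k\partial_iu_{ab}/u_{ab}\big):\Gamma\to\calO_F\]
is congruent modulo $p^{2k-3}$ to the coboundary of some $b\in\calO_\bfF$. The class of $b$ is fixed by the kernel of $G_F\to\Gamma$. By (a), the class of $pb$ comes from the completed Kummer tower over $\calO_F$. Projecting to the summand $\calO_F$ in (b), on which $\Gamma$ acts trivially, we get $p\chi\equiv0$ modulo $p^{2k-3}$. This proves Item (2).
\end{proof}

\subsection{The ramification theorem}
Let $\mu\geq0$. We say that a derivation $\partial$ is \emph{$\mu$-bounded} on $F$ if
\[v(\partial^jf/j!)\geq v(f)-j\mu\quad\text{for all }f\in F\text{ and }j\geq0 .\]
In this case $v(\partial u/u)\geq-\mu$ for all $u\in F^\times$, so $\partial$ takes values of valuation at least $-\mu$ on $\Lambda_F$. Conversely, every $\partial\in\Lambda_F^\vee$ preserves $\calO_F$ and is therefore $1$-bounded. The following lemma is a generic disc argument in the manner of Dwork--Robba \cite{DR}.

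\begin{lem}\label{lem:Taylor}
Let $\partial$ be $\mu$-bounded on $F$. Let $F'$ be generated over $F$ by the $p$-th roots of finitely many elements $u\in F^\times$, each satisfying $v(\partial u/u)+\mu\geq e$. Then $\partial$ is $(\mu+p^{3-e})$-bounded on $F'$.
\end{lem}
\begin{proof}
Let $\tau:F'\to F'[[Z]]$ be the ring homomorphism $f\mapsto\sum\partial^j(f)Z^j/j!$. Put $\mu'=\mu+p^{3-e}$. Let $\mathcal T$ be the ring of series $\sum f_jZ^j$ with $v(f_j)+j\mu'\to\infty$, and let $v'$ be its Gauss valuation $\min_j(v(f_j)+j\mu')$. For $f\in F$, we have $\tau(f)\in\mathcal T$ and $v'(\tau f)=v(f)$. For each given $u$,
\[\log\frac{\tau u}u=\sum_{j\geq1}\frac1j\cdot\frac{\partial^{j-1}(\partial u/u)}{(j-1)!}\,Z^j .\]
The Gauss valuation of the $j$-th term is at least $e+jp^{3-e}-v(j)$. This tends to infinity. It is at least $3$, because $jp^{3-e}\geq p^{v(j)+3-e}\geq v(j)+3-e$. Therefore
\[\tau(u^{1/p})=u^{1/p}\exp\Big(\frac1p\log\frac{\tau u}u\Big)\in\mathcal T,\]
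and so $\tau(F')\subset\mathcal T$. Now $v'\circ\tau$ is a valuation on $F'$ that extends the valuation of the complete field $F$. Hence it equals $v$, which is the assertion.
\end{proof}

\begin{thm}\label{thm:ramification}
There is an integer $c=c(p,N)$ such that for all $x\in X^\dv$ and $n\geq4$,
\[\Lambda_x+p^{-n}\Theta_x\subset\Lambda_{x,n}\subset p^{-c}(\Lambda_x+p^{-n}\Theta_x)\qquad\text{and}\qquad\Lambda_{x,n}\subset p^{-n-c}\Lambda_x .\]
\end{thm}
\begin{proof}
The first inclusion is Proposition \ref{prop:Kummer}(2), applied on $X_n$ with $k=n$.

Let $F'$ be the maximal unramified subextension of $F_4/F$. Then $F_4/F'$ is a tower of at most $4N^2$ Kummer extensions of degree $p$. Lemma \ref{lem:Taylor} always applies with $e=0$. So every element of $\Lambda_{F'}^\vee$ is $c_1$-bounded on $F_4$, where $c_1=1+4N^2p^3$. Thus
\begin{equation}\label{equ:first layers}
\Theta_x\subset\Lambda_{x,4}\subset p^{-c_1}\Lambda_x .
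\end{equation}

Put $L=\Lambda_{x,4}+p^{-n}\Theta_x$. By Proposition \ref{prop:Kummer}(1), this lattice is defined over $F_4$. Let $\partial\in\Omega_{F_4}^\vee$ belong to $L^\vee$. Define
\[\mu_4=1,\qquad\mu_{k+1}=\mu_k+p^{3-e_k},\qquad e_k=\min(n-k,\,k-4).\]
We claim that $\partial$ is $\mu_k$-bounded on $F_k$ for $4\leq k\leq n$. This is clear for $k=4$. Assume it for some $k<n$, and apply Proposition \ref{prop:Kummer}(2) on $X_k$. As $\partial$ maps $\Theta_x$ into $p^n\calO_\bfF$, we obtain
\[v(\partial u_{ab}/u_{ab})\geq\min(n-k,\ k-4-\mu_k)\geq e_k-\mu_k .\]
Lemma \ref{lem:Taylor} now gives the claim for $k+1$.

Each non-negative integer occurs at most twice among the $e_k$, so $\mu_n\leq1+4p^3$. Since $\partial\in L^\vee$ was arbitrary, $\Lambda_{x,n}\subset p^{-1-4p^3}L$. Together with \eqref{equ:first layers}, this gives the remaining two inclusions.
\end{proof}

\section{A local asymptotic formula}\label{sec:local}

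Keep the notations of \S\ref{sec:ramification}, and assume that $K_X$ is ample. Let $r$ be the rank of $\calN$. Let $w_n$ be the restriction of $w_{X_n}$ to $\bigoplus R_m(X)$, so that
\[w_n(s)=\inf_{x\in X^\dv}v_{\Lambda_{x,n}}(s),\qquad w_0=w_X .\]
By Theorem \ref{thm:ramification}, we have on $R_m$
\begin{equation}\label{equ:trivial bound}
0\leq w_n-w_0\leq d(n+c)m .
\end{equation}
The purpose of this section is to prove the following result.

\begin{thm}\label{thm:local}
We have $\lim_{n\to\infty}\rE(w_n,w_0)/n=\sigma(\calN)$.
\end{thm}

\subsection{Sections of small norm}
The next proposition is a Schwarz lemma for the norms $w_n$. Its proof uses the approximation of a valuation by monomial valuations, as in \cite{JM}.

\begin{prop}\label{prop:Schwarz}
If $0\leq t\leq r$ and $0\neq s\in V^t_m$, then $\liminf_n w_n(s)/n\geq mt$.
\end{prop}
\begin{proof}
Suppose not. Then there are $\varepsilon>0$ and points $x_n\in X^\dv$, for $n$ in an infinite set, with $v_{\Lambda_{x_n,n}}(s)\leq m(t-\varepsilon)n$. We may assume that all $x_n$ lie in a compact subset of $U^\an$, where $U$ is an affine open with \'etale coordinates $z_1,\dots,z_d$. Put $\omega_0=dz_1\wedge\dots\wedge dz_d$, write $s=g\omega_0^m$, and choose generators $\eta_i$ of $\calN$ on $U$.

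\textbf{Step 1: a limit valuation.} Fix a non-principal ultrafilter on the set of indices, and put $\nu(f)=\lim v_{x_n}(f)/n\in[0,\infty]$ for $f\in\calO(U)$. This is a semivaluation that is trivial on $C$.

A \emph{test form of weight $j$} is a non-zero wedge product $\omega$ of $j$ of the $\eta_i$ and $d-j$ forms of the shape $dz_i$ or $\dlog f$, with $f\in C(X)^\times$. By Theorem \ref{thm:ramification} and Lemma \ref{lem:comparison}, $v_{\Lambda_{x_n,n}}(\omega)\geq jn-O(1)$. Therefore
\begin{equation}\label{equ:test-n}
\tfrac1mv_{x_n}(g)-v_{x_n}(\omega/\omega_0)+jn\leq(t-\varepsilon)n+O(1).
\end{equation}

Suppose that the prime ideal $\{\nu=\infty\}$ is non-zero. In characteristic $0$, it is not stable under all the $\partial/\partial z_i$. So, after renumbering, there is $f\neq0$ with $\nu(f)=\infty$ and $\nu(\partial f/\partial z_1)<\infty$. The test form $\dlog f\wedge dz_2\wedge\dots\wedge dz_d$ then contradicts \eqref{equ:test-n}. Hence $\nu$ is a real valuation of $C(X)$ with center in $U$, and every test form of weight $j$ satisfies
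\begin{equation}\label{equ:test}
\tfrac1m\nu(g)-\nu(\omega/\omega_0)+j\leq t-\varepsilon .
\end{equation}

\textbf{Step 2: a nearby divisor.} By \eqref{equ:test}, the number
\[A=\sup_{f_1,\dots,f_d}-\nu(\dlog f_1\wedge\dots\wedge\dlog f_d/\omega_0)\]
is finite. Fix $0<\varepsilon'<\varepsilon/5$, and choose $f_1,\dots,f_d$ giving a value larger than $A-\varepsilon'$. For sets of indices with $|I|+|J|=d$, put
\[h_{IJ}=\Big(\bigwedge_{i\in I}\eta_i\wedge\bigwedge_{i\in J}\dlog f_i\Big)/\omega_0 .\]
Choose a modification $Y$ with a simple normal crossings divisor that contains the exceptional locus and the divisors of $g$ and of all non-zero $h_{IJ}$. Let $D_1,\dots,D_k$ be its components through the center of $\nu$ on $Y$.

If $k=0$, then $\nu$ vanishes on $g$ and on the non-zero $h_{IJ}$. Some $h_{IJ}$ with $|I|=r$ is non-zero, so \eqref{equ:test} gives $r\leq t-\varepsilon$, which is false. Hence $k\geq1$.

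Choose \'etale coordinates $y_1,\dots,y_d$ near the center, such that $y_i$ defines $D_i$ for $i\leq k$ and is a unit for $i>k$. Then $\dlog y_1\wedge\dots\wedge\dlog y_d/\omega_0$ is a unit times $\prod_{i\leq k}y_i^{-A(D_i)}$. So $\sum_{i\leq k}\nu(y_i)A(D_i)\leq A$.

Take positive rational numbers $b_i$ close to $\nu(y_i)$. The monomial valuation in $y_1,\dots,y_k$ with weights $b_i$ has the form $b\cdot\ord_E$, with $bA(E)=\sum b_iA(D_i)$. The functions $g$ and $h_{IJ}\neq0$ are monomials up to units. So, if the $b_i$ are close enough, $b\ord_E$ and $\nu$ differ by less than $\varepsilon'$ on these functions, and $bA(E)<A+\varepsilon'$.

\textbf{Step 3: the contradiction.} The forms $\dlog f_i$ span a sublattice of $\Omega_E$ of colength
\[e=A(E)+\ord_E(\dlog f_1\wedge\dots\wedge\dlog f_d/\omega_0).\]
By Step 2, $be<3\varepsilon'$. Fix an integer $0\leq j\leq r$. The products of $j$ of the $\eta_i$ with elements of $\wedge^{d-j}\Omega_E$ span $\varpi^{a_E(j)}\det\Omega_E$, which is generated by $\varpi^{a_E(j)-A(E)}\omega_0$. By \eqref{equ:colength}, some $h_{IJ}$ with $|I|=j$ satisfies $\ord_Eh_{IJ}\leq a_E(j)-A(E)+e$. Now \eqref{equ:test} gives
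\[b\Big(\tfrac1m\ord_E(s)-a_E(j)+A(E)\Big)+j\leq t-\varepsilon+5\varepsilon'<t .\]
By linear interpolation, the same inequality holds for every real $j\in[0,r]$. For $j=t$, it contradicts $s\in V^t_m$.
\end{proof}

\subsection{Taylor coefficients}
The definition of $\rE(w_n,w_0)$ lets $m\to\infty$ before $n\to\infty$. To control this, we use triangular systems of Taylor coefficients, as in the theory of Okounkov bodies and Chebyshev transforms \cite{LM,WN}.

A \emph{frame} on a modification $Y$ consists of a closed point $y$, a regular system of parameters $z_1,\dots,z_d$ at $y$, and a generator $\omega_0$ of $K_X$ near $\pi(y)$. For $s\in R_m$, write $s/\omega_0^m=\sum_\alpha l_\alpha(s)z^\alpha$. The \emph{leading exponent} of $s\neq0$ is the lexicographically least $\alpha$ with $l_\alpha(s)\neq0$. We call $s$ \emph{monic} if this coefficient is $1$.

Let $W_m\subset R_m$ be the complete linear series of $\pi^*K_X-D$, for an effective $\bQ$-divisor $D$ on $Y$. We use the following facts from \cite[\S\S1--3]{LM}.
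\begin{enumerate}
\item[(O1)] The elements of $W_m$ have exactly $\dim W_m$ leading exponents $\alpha$, and these satisfy $|\alpha|=O(m)$.
\item[(O2)] Let $\varepsilon>0$, and let $q$ be sufficiently large and divisible. Fix a monic basis of $W_q$ with distinct leading exponents. For all large multiples $m$ of $q$, the monomials in this basis realize all but at most $\varepsilon m^d$ of the leading exponents of $W_m$.
\end{enumerate}
If $\pi^*K_X-D$ is not big, then (O2) is trivial, because $\dim W_m=o(m^d)$.

\begin{lem}\label{lem:coefficients}
Fix a frame. The following hold for $s\in R_m$ and $n\geq4$, with implied constants independent of $s$, $m$, $n$ and $\alpha$.
\begin{enumerate}
\item[(1)] $v(l_\alpha(s))\geq w_0(s)-O(m+|\alpha|)$.
\item[(2)] $v(l_\alpha(s))\geq w_n(s)-rmn-O(m+|\alpha|)$.
\item[(3)] Suppose that $y$ is a general point of a prime divisor $E=\{z_1=0\}$. Let $0<t\leq r$, and assume $\alpha_1<m(a_E(t)-A(E))$. Then
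\[v(l_\alpha(s))\geq w_n(s)-tmn-O(m+|\alpha|).\]
\end{enumerate}
\end{lem}
\begin{proof}
Choose generators $\eta_i$ of $\calN$ near $\pi(y)$. For a large integer $c_0$, the $z_i$ identify a neighborhood of $y$ with the closed polydisc $v(z_i)\geq c_0$. For rational $\lambda\geq0$, let $x$ be the Gauss point with $v(z_1)=c_0+\lambda$ and $v(z_i)=c_0$ for $i>1$. It is divisorial, and $\Lambda_x$ has the basis $\dlog z_i$. We have
\begin{equation}\label{equ:Gauss}
w_n(s)\leq v(l_\alpha(s))+\lambda\alpha_1+c_0|\alpha|+m\,v_{\Lambda_{x,n}}(\omega_0).
\end{equation}
This also holds for $n=0$, and with $\lambda=0$ it proves Item (1).

Let $b_j(x)$ be the least valuation of a $j\times j$ minor of the $\eta_i$ in a basis of $\Lambda_x$. By Theorem \ref{thm:ramification} and Lemma \ref{lem:comparison}, we have, uniformly in $\lambda$,
\begin{equation}\label{equ:weight}
v_{\Lambda_{x,n}}(\omega_0)\leq v_{\Lambda_x}(\omega_0)+\max_{0\leq j\leq r}\big(jn-b_j(x)\big)+O(1).
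\end{equation}
With $\lambda=0$, this proves Item (2).

For Item (3): Use the basis $\dlog z_1,dz_2,\dots,dz_d$ near $y$. In this basis, $\omega_0$ is a unit times $z_1^{A(E)}$, and the $j\times j$ minors of the $\eta_i$ are divisible by $z_1^{a_E(j)}$. So, for $c_0$ large,
\[v_{\Lambda_x}(\omega_0)=\lambda A(E)+O(1),\qquad b_j(x)\geq\lambda a_E(j)-O(1).\]
Let $u$ be the left derivative of $a_E$ at $t$. It is a positive integer, because $a_E(t)>0$. Take $\lambda=n/u$. By convexity, $a_E(j)\geq a_E(t)+u(j-t)$. So \eqref{equ:weight} gives
\[v_{\Lambda_{x,n}}(\omega_0)\leq tn-\lambda\big(a_E(t)-A(E)\big)+O(1).\]
Substitute this in \eqref{equ:Gauss} and use the assumption on $\alpha_1$.
\end{proof}

\subsection{The limit}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:local}}]
If $r=0$, then $\Theta_x=0$ for all $x$, and Theorem \ref{thm:ramification} gives
\begin{equation}\label{equ:zero Higgs}
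0\leq\rE(w_n,w_0)\leq dc .
\end{equation}
Assume $r>0$. Fix an integer $k\geq2$, put $t_i=ir/k$, and fix $\varepsilon>0$. Below, $m$ runs through the large multiples of an integer $q$ for which (O2) holds for all the finitely many series in question. Implied constants are independent of $m$ and $n$.

\textbf{Step 1: the lower bound.} By Lemma \ref{lem:finite}, there is a modification $Y$ with $V^{t_i}_Y\subset V^{t_{i-1}}$ for $2\leq i\leq k$. Fix one frame on $Y$, and fix bases of the $V^{t_i}_{Y,q}$ as in (O2). Let $\calA_i$ be the set of leading exponents of the monomials in the $i$-th basis that lie in $R_m$. Then
\[\#\calA_i\geq\dim V^{t_i}_{Y,m}-\varepsilon m^d .\]
For $\alpha\in\bigcup_{i\geq2}\calA_i$, let $i(\alpha)$ be the largest $i$ with $\alpha\in\calA_i$. Let $s_\alpha$ be a monomial in the $i(\alpha)$-th basis with leading exponent $\alpha$.

Apply Proposition \ref{prop:Schwarz} to the finitely many basis elements. It gives an $n_0$, independent of $m$, such that
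\[w_n(s_\alpha)\geq(t_{i(\alpha)-1}-\varepsilon)mn\quad\text{for }n\geq n_0 .\]
The matrix $(l_\alpha(s_\beta))$ is unitriangular. By \eqref{equ:Hadamard} and Lemma \ref{lem:coefficients}(1), $w_0^{\det}(\bigwedge s_\alpha)\leq O(m^{d+1})$ on the span of the $s_\alpha$. Each $\alpha$ lies in at most $i(\alpha)-1$ of the sets $\calA_i$, so $\sum_\alpha t_{i(\alpha)-1}\geq\frac rk\sum_{i\geq2}\#\calA_i$. By \eqref{equ:codim}, \eqref{equ:Hadamard} and \eqref{equ:trivial bound},
\[\delta(R_m;w_n,w_0)\geq mn\Big(\frac rk\sum_{i=2}^k\#\calA_i-\varepsilon\dim R_m\Big)-O(m^{d+1}).\]
Divide by $mn\dim R_m$. Let $m\to\infty$, then $n\to\infty$, and then $\varepsilon\to0$. We get
\[\liminf_n\frac{\rE(w_n,w_0)}n\geq\frac r{k\,(K_X^d)}\sum_{i=2}^k\Phi(t_i).\]

\textbf{Step 2: the upper bound.} Let $Y$ be any modification. We pass from $V^{t_i}_Y$ to $V^{t_{i+1}}_Y$ by imposing the finitely many non-trivial conditions $\ord_E(s)\geq m(a_E(t_{i+1})-A(E))$ one at a time. This gives a chain of complete linear series
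\[R=W^0\supset W^1\supset\dots\supset W^b=V^r_Y,\]
and we put $W^{b+1}=0$.

Suppose that $e<b$ and that $W^{e+1}$ is cut out of $W^e$ by the condition for $(E,t_{i+1})$. Put $\tau_e=t_{i+1}$, and choose a frame at a general point of $E=\{z_1=0\}$. Call an exponent $\alpha$ \emph{new} if $\alpha_1<m(a_E(\tau_e)-A(E))$. For $e=b$, put $\tau_b=r$, choose any frame, and call every exponent new. In both cases, $W^e_m$ has exactly $\dim W^e_m/W^{e+1}_m$ new leading exponents. For a new $\alpha$, the coefficient $l_{e,\alpha}$ in the $e$-th frame vanishes on $W^{e+1}_m$.

By (O2), all but $\varepsilon m^d$ of the new leading exponents of $W^e_m$ are realized by monomials $s_{e,\alpha}$ in a fixed monic basis of $W^e_q$. These satisfy $w_0(s_{e,\alpha})\geq-O(m)$. Order the pairs $(e,\alpha)$ lexicographically. Then the matrix $(l_{e,\alpha}(s_{e',\alpha'}))$ is unitriangular. In particular, the span $R'$ of the $s_{e,\alpha}$ has codimension at most $(b+1)\varepsilon m^d$ in $R_m$.

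By Lemma \ref{lem:coefficients}(2) and (3), $v(l_{e,\alpha}(s))\geq w_n(s)-\tau_emn-O(m)$ for all $s\in R_m$. So \eqref{equ:Hadamard} and summation by parts give
\begin{align*}
\delta(R';w_n,w_0)&\leq mn\sum_{e=0}^b\tau_e\dim(W^e_m/W^{e+1}_m)+O(m^{d+1})\\
&=mn\,\frac rk\sum_{i=0}^{k-1}\dim V^{t_i}_{Y,m}+O(m^{d+1}).
\end{align*}
By \eqref{equ:codim} and \eqref{equ:trivial bound}, replacing $R'$ by $R_m$ adds at most $(b+1)\varepsilon d(n+c)m^{d+1}$. Take limits as in Step 1, and then pass to the infimum over the directed set of all $Y$. We get
\[\limsup_n\frac{\rE(w_n,w_0)}n\leq\frac r{k\,(K_X^d)}\sum_{i=0}^{k-1}\Phi(t_i).\]

As $\Phi$ is monotone and bounded, the bounds of both steps tend to $\sigma(\calN)$ when $k\to\infty$.
\end{proof}

\begin{prop}\label{prop:nondegenerate}
If $\calN=\Omega^1_X$, then $\rE(w_n,w_0)=dn+O(1)$.
\end{prop}
\begin{proof}
Cover $X^\an$ by compact sets as in the proof of Lemma \ref{lem:Kahler norm}. On each of them, Lemma \ref{lem:comparison} and Theorem \ref{thm:ramification} give $v_{\Lambda_{x,n}}(dz_1\wedge\dots\wedge dz_d)\geq dn-O(1)$. So $w_n\geq w_\calL+dmn-O(m)$ for a model norm $w_\calL$. Now use Lemma \ref{lem:Kahler norm} and \eqref{equ:trivial bound}.
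\end{proof}

\section{The canonical height in $p$-adic Lie towers}\label{sec:global}

\subsection{The global formula}
Let $X$ be smooth and projective over $\Qbar$ with $K_X$ ample, and let $\bL$ be a $\bZ_p$-local system on $X$. For each $\iota:\Qbar\to C$, choose a Higgs bundle associated to $\bL$ on $X_\iota$, with sheaf of entries $\calN_\iota$. Write $\rE_n(\iota)$ for the number $\rE(w_n,w_0)$ attached to $X_\iota$.

\begin{thm}\label{thm:global}
The function $\iota\mapsto\sigma(\calN_\iota)$ is measurable and independent of the choices, and
\[h(X_n)=\Big(\int\sigma(\calN_\iota)\,d\iota\Big)\cdot n\log p+o(n).\]
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:local terms} to $X_n\to X$. The group of $X_n\to X_1$ is a $p$-group. For $\ell\neq p$, inertia groups at $\ell$-adic divisorial points are $\ell$-groups. So this cover is unramified at such points and does not change their K\"ahler lattices. Hence the terms with $\ell\neq p$ do not depend on $n\geq1$, and
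\begin{equation}\label{equ:global}
h(X_n)=\log p\int\rE_n(\iota)\,d\iota+O(1).
\end{equation}
Each $\rE_n$ is locally constant. By Theorem \ref{thm:local}, $\rE_n(\iota)/n\to\sigma(\calN_\iota)$ for every $\iota$. By \eqref{equ:trivial bound}, $0\leq\rE_n\leq d(n+c)$, where $c$ does not depend on $\iota$. The theorem follows by dominated convergence.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:intro-extreme}}]
For Item (1): If $\calN_\iota=0$ almost everywhere, use \eqref{equ:zero Higgs} and \eqref{equ:global}. Otherwise, the integral in Theorem \ref{thm:global} is positive by Proposition \ref{prop:sigma}(1).

For Item (2): The upper bound follows from \eqref{equ:trivial bound} and \eqref{equ:global}. The equivalence follows from Proposition \ref{prop:sigma}(3). If $X$ and $\bL$ descend to a number field $K$, then $\rE_n(\iota)$ depends only on $\iota|_K$. So the integral in \eqref{equ:global} is a fixed finite sum, and Proposition \ref{prop:nondegenerate} applies to each term.
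\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:intro-geometric}}]
The morphism $f$ descends to a number field. By \S\ref{ssec:Higgs}, we may take for $\calN_\iota$ the base change of the sheaf of entries of the Kodaira--Spencer field, which is defined over $\Qbar$. Its base change to $\bC$ is $\calN$. For every $\iota$, there is a field isomorphism $C\cong\bC$ carrying $\iota$ to the given complex embedding. The definition of $\sigma$ is algebraic, so $\sigma(\calN_\iota)=\sigma(\calN)$. Now apply Theorem \ref{thm:global} and Proposition \ref{prop:sigma}.
\end{proof}

\subsection{An example}
\begin{exam}[$\bZ_p$-towers]\label{exam:abelian}
Let $X$ be defined over $C$, and let $\bL$ be the extension of $\bZ_p$ by $\bZ_p$ given by a character $\pi_1(X)\to\bZ_p$. By functoriality, $\theta$ is strictly upper triangular. Its one entry is a global $1$-form $\eta$, and we may take $\calN=\calO_X\cdot\eta$. The form $\eta$ is closed.

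Assume that $\eta\neq0$ has isolated zeros $y_i$. Assume also that formally at $y_i$ we have $\eta=df_i$, where $f_i$ has multiplicity $k_i$ and smooth projectivized tangent cone. Let $Y$ be the blow-up of these points, and let $E_i$ be the preimage of $y_i$. Near $E_i=\{z_1=0\}$, write $f_i=z_1^{k_i}g$. Then
\[\eta=z_1^{k_i}(k_ig\dlog z_1+dg),\]
and the second factor does not vanish along $E_i$ as a logarithmic form. So Proposition \ref{prop:sigma}(4) applies, with $a_{E_i}(t)=k_it$ and $A(E_i)=d$.

Write $u_+=\max(u,0)$, and suppose that $\pi^*K_X-\sum(k_i-d)_+E_i$ is nef. Then $\pi^*K_X-D_{Y,t}$ is nef for all $t\leq1$, and its volume is $(K_X^d)-\sum(k_it-d)_+^d$. Therefore
\[\sigma(\calN)=1-\frac1{(d+1)(K_X^d)}\sum_i\frac{(k_i-d)_+^{d+1}}{k_i}.\]
For a curve of genus $g$, the assumptions hold for every $\eta\neq0$. If its zeros have orders $m_i$, we get
\[\sigma(\calN)=1-\frac1{4g-4}\sum_i\frac{m_i^2}{m_i+1}.\]
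Thus a form with non-degenerate zeros has $\sigma=3/4$ when $d=1$, and $\sigma=1$ when $d\geq2$.
\end{exam}

\begin{thebibliography}{AGT16}

\bibitem[AB24]{AB} Rolf Andreasson and Robert J. Berman: {\it Canonical heights, periods and the Hurwitz zeta function}, arXiv preprint, 2024.

\bibitem[AGT16]{AGT} Ahmed Abbes, Michel Gros, and Takeshi Tsuji: {\it The $p$-adic Simpson correspondence}, Ann. of Math. Stud. 193, Princeton University Press, 2016.

\bibitem[AU97]{AU} Ahmed Abbes and Emmanuel Ullmo: {\it Auto-intersection du dualisant relatif des courbes modulaires $X_0(N)$}, J. Reine Angew. Math. 484, 1997.

\bibitem[BC18]{BC} Debargha Banerjee and Chitrabhanu Chaudhuri: {\it Semi-stable models of modular curves $X_0(p^2)$ and some arithmetic applications}, arXiv:1802.06968.

\bibitem[BE21]{BE} S\'ebastien Boucksom and Dennis Eriksson: {\it Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378, 2021.

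\bibitem[BH21]{BH} Jan Hendrik Bruinier and Benjamin Howard: {\it Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.

\bibitem[BLR95]{BLR} Siegfried Bosch, Werner L\"utkebohmert, and Michel Raynaud: {\it Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119, 1995.

\bibitem[CM15]{CM} Huayi Chen and Catriona Maclean: {\it Distribution of logarithmic spectra of the equilibrium energy}, Manuscripta Math. 146, 2015.

\bibitem[DEL00]{DEL} Jean-Pierre Demailly, Lawrence Ein, and Robert Lazarsfeld: {\it A subadditivity property of multiplier ideals}, Michigan Math. J. 48, 2000.

\bibitem[DR79]{DR} Bernard Dwork and Philippe Robba: {\it On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256, 1979.

\bibitem[Fal05]{Fal} Gerd Faltings: {\it A $p$-adic Simpson correspondence}, Adv. Math. 198, 2005.

\bibitem[GvP22]{GvP} Miguel Grados and Anna-Maria von Pippich: {\it Self-intersection of the relative dualizing sheaf on modular curves $X(N)$}, arXiv:2205.11437.

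\bibitem[He24]{He} Tongmu He: {\it Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv preprint, 2024.

\bibitem[Heu23]{Heu} Ben Heuer: {\it A $p$-adic Simpson correspondence for smooth proper rigid varieties}, arXiv:2307.01303.

\bibitem[Hyo87]{Hyo} Osamu Hyodo: {\it Wild ramification in the imperfect residue field case}, Adv. Stud. Pure Math. 12, 1987.

\bibitem[Jav14]{Jav} Ariyan Javanpeykar: {\it Polynomial bounds for Arakelov invariants of Belyi curves}, Algebra Number Theory 8, 2014.

\bibitem[JM12]{JM} Mattias Jonsson and Mircea Musta\c t\u a: {\it Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62, 2012.

\bibitem[K\"uh09]{Kuh} Ulf K\"uhn: {\it On the arithmetic self-intersection number of the dualizing sheaf on arithmetic surfaces}, arXiv:0906.2056.

\bibitem[Laz04]{Laz} Robert Lazarsfeld: {\it Positivity in algebraic geometry II}, Springer, 2004.

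\bibitem[LM09]{LM} Robert Lazarsfeld and Mircea Musta\c t\u a: {\it Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42, 2009.

\bibitem[LZ17]{LZ} Ruochuan Liu and Xinwen Zhu: {\it Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207, 2017.

\bibitem[May12]{May} Hartwig Mayer: {\it Self-intersection of the relative dualizing sheaf on modular curves $X_1(N)$}, arXiv:1212.1294.

\bibitem[MU98]{MU} Philippe Michel and Emmanuel Ullmo: {\it Points de petite hauteur sur les courbes modulaires $X_0(N)$}, Invent. Math. 131, 1998.

\bibitem[Oda15]{Oda} Yuji Odaka: {\it Canonical K\"ahler metrics and arithmetics: generalizing Faltings heights}, arXiv:1508.07716.

\bibitem[RC22a]{RC} Juan Esteban Rodr\'iguez Camargo: {\it Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[RC22b]{RC-Shimura} Juan Esteban Rodr\'iguez Camargo: {\it Locally analytic completed cohomology}, arXiv preprint, 2022.

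\bibitem[Sch13]{Sch} Peter Scholze: {\it $p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1, 2013.

\bibitem[Sen72]{Sen} Shankar Sen: {\it Ramification in $p$-adic Lie extensions}, Invent. Math. 17, 1972.

\bibitem[SM26]{X0} {\it Semistable models of $X_0(p^r)$ over number fields}, arXiv:2612.40692.

\bibitem[SW24]{SW} Mao Sheng and Yupeng Wang: {\it The small $p$-adic Simpson correspondence in the semi-stable reduction case}, arXiv preprint, 2024.

\bibitem[Tem14]{Tem} Michael Temkin: {\it Metrization of differential pluriforms on Berkovich analytic spaces}, arXiv:1410.3079.

\bibitem[WN14]{WN} David Witt Nystr\"om: {\it Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. 47, 2014.

\bibitem[Zha95]{Zha} Shouwu Zhang: {\it Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8, 1995.

\end{thebibliography}
\end{document}
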